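\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bt}{\beta_{\mathrm t}}
\newcommand{\lc}{\lambda_{\mathrm c}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}
\newtheorem{ex}[thrm]{Example}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}

\begin{document}

\title{Sharp first-order phase transition for loop representations of quantum spin systems in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study random loops with weight $\theta^{\#\text{loops}}$ on $\Z^d$, for integer $\theta\geq3$ and in the reflection positive range of parameters. These models represent the spin-1 nematic and the $SU(\theta)$ antiferromagnets. For large $d$ we prove that exponential decay gives way to macroscopic loops at a single temperature, where the energy and the order parameter both jump. We find this temperature to leading order in $1/d$. It differs from the critical temperature on trees, which disproves the spin-1 case of a conjecture of Bj\"ornberg and Ueltschi.
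\end{abstract}

\section{Introduction}

In a random loop model every vertex of a graph carries a circle, and neighbouring circles are joined by `links' that fall according to Poisson processes of intensity $\beta$. A link is a cross with probability $u$ and a bar otherwise. A particle that runs along the circles and passes over every link it meets, turning round at the bars, traces out a loop. One asks for which $\beta$ there are long loops, and in what way they appear. For independent links, long loops are known to occur on the complete graph \cite{S}, on trees \cite{A,H} and on $\Z^d$ with $d\geq5$ \cite{ES}.

Quantum spin systems arise when every loop receives an integer weight $\theta\geq 2$, as was shown by T\'oth \cite{T}, Aizenman and Nachtergaele \cite{AN} and Ueltschi \cite{U}. The value $\theta=2$ gives spin-$\frac12$ XXZ models, and $\theta=3$ gives the spin-1 bilinear-biquadratic model in its nematic range. On $\Z^d$, loops have exponential tails for small $\beta$ \cite{GUW}. For $u\leq\frac12$, large $\beta$ and $d$ large enough, Ueltschi \cite{U} obtained macroscopic loops by the method of reflection positivity \cite{FSS,DLS}; see \cite{BK} for improved bounds. Low temperature order has recently been established for the Heisenberg ferromagnet as well \cite{O}. These results leave a range of temperatures untreated. They do not locate the transition, determine its order, or exclude an intermediate phase.

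The transition has been located on trees of large degree. Betz, Ehlert and Lees \cite{BEL} observed that the first link on an edge of a tree merges two loops, and so costs a factor $1/\theta$, while any further link gains at most a factor $\theta$. They deduced that with $D$ children per vertex long loops appear at $\beta\approx\theta/D$. Bj\"ornberg and Ueltschi \cite{BU} independently found this term and the next one. They conjectured that their formula, with $D=2d-1$, is valid on $\Z^d$. For the spin-1 nematic their prediction reads \cite[Section 1.2]{BU}
\begin{equation}\label{eq:conj}
\beta_{\mathrm c}=\frac{3}{2d}+\frac{3}{2d^2}\Big[1-\frac34(1-u^2)\Big]+o(d^{-2}).
\end{equation}

Here we work on $\Z^d$ itself, for integer $\theta\geq3$, $u\leq\frac12$ and large $d$. We show that there is a point $\bt$ such that loops have exponential tails for all $\beta<\bt$, at a rate that does not degenerate as $\beta\uparrow\bt$, and macroscopic loops exist for all $\beta>\bt$. The transition is of first order, and $2d\bt$ tends to $2\frac{\theta-1}{\theta-2}\log(\theta-1)$, which is less than $\theta$. In particular the leading term of (\ref{eq:conj}) is not correct: $3$ has to be replaced by $4\log2$. The lattice orders before the branching mechanism seen on trees becomes supercritical.

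The closest earlier work is that of Biskup and Chayes \cite{BC}, continued in \cite{BCC}. They used infrared bounds to transfer first-order transitions from mean-field theory to \emph{classical} spin systems, and Section \ref{sec:long} adapts their method to our quantum systems. Biskup, Chayes and Starr \cite{BCS} transferred classical transitions to quantum systems of large spin. The limiting constant above is that of the mean-field Potts model, and Bj\"ornberg \cite{B} found it for $u=1$ on the complete graph.

A comparison with mean-field theory only shows that the order parameter is small below $\bt$. To prove that it vanishes, and that loops have exponential tails, we use the idea of \cite{BEL}. We insert links one by one along a path. Each costs a factor close to $1/\theta$, unless it lands on a loop that the path has met before. On a tree the geometry prevents such returns; on the lattice we show by Gaussian domination that they are rare throughout the disordered phase. Links then branch at a rate close to $2d\beta/\theta$, which is below $1$ precisely because the transition comes earlier than on the tree. To pass from short paths to long ones we use a binary renormalisation scheme of the kind known from random interlacements and the free field \cite{PR,R}.

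\section{Definition and main result}

Fix an integer $\theta\geq3$, a parameter $u\in[0,\frac12]$ and $d\geq5$. Let $\Lambda=(\Z/N\Z)^d$ with $N\geq4$ even, and let $\mathcal E$ be its set of nearest neighbour edges. Distances $|x-y|$ are taken in the supremum norm. A fixed finite subset of $\Z^d$ is regarded as a subset of $\Lambda$ for large $N$.

Every edge carries two independent Poisson processes on the circle $[0,1)_{\mathrm{per}}$: crosses with intensity $\beta u$ and bars with intensity $\beta(1-u)$. We call their points \emph{links} and denote their joint law by $\rho$. A realisation $\omega$ divides $\Lambda\times[0,1)_{\mathrm{per}}$ into a set $\mathcal L(\omega)$ of loops. A loop follows the circle at $x$ until it meets a link on an edge $\{x,y\}$. It then continues at $y$, in the same direction after a cross and in the opposite direction after a bar \cite{U}. Let $|\gamma|$ be the Lebesgue measure of a loop $\gamma$. For $h\geq0$ we set
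\begin{equation}
w(\ell):=\theta-1+\e^{h\ell},\qquad
\mathcal W(\omega):=\prod_{\gamma\in\mathcal L(\omega)}w(|\gamma|),\qquad
\PP_{\beta,h}(\dd\omega):=\frac{\mathcal W(\omega)\rho(\dd\omega)}{\int\mathcal W\,\dd\rho}.
\end{equation}
The case of main interest is $\PP_\beta:=\PP_{\beta,0}$, where $\mathcal W=\theta^{\#\text{loops}}$. We write $x\leftrightarrow y$ if $(x,0)$ and $(y,0)$ lie on the same loop. A path is \emph{open} if each of its edges carries a link, and $E^{0\to R}$ is the event that an open path leads from $0$ to distance $R$. This event occurs whenever a loop visiting $0$ reaches distance $R$.

The quantum system lives on $\bigotimes_{x\in\Lambda}\mathbb C^\theta$ and has the Hamiltonian
\begin{equation}
H:=-\sum_{\{x,y\}\in\mathcal E}K_{xy},\qquad K:=uT+(1-u)Q,
\end{equation}
where $T:=\sum_{a,b}|a,b\rangle\langle b,a|$ and $Q:=\sum_{a,b}|a,a\rangle\langle b,b|$. It is invariant under the global action of $O(\theta)$. For a real symmetric $\theta\times\theta$ matrix $W$, with copy $W_x$ at site $x$, let $\langle\cdot\rangle_{\beta,W}$ be the state with density matrix proportional to $\exp(-\beta H+\sum_xW_x)$, and let
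\begin{equation}
p_\Lambda(\beta,W):=\frac1{|\Lambda|}\log\Tr\exp\Big(-\beta H+\sum_xW_x\Big),\qquad p:=\lim_{N\to\infty}p_\Lambda .
\end{equation}
It is standard that the limit exists and that these functions are convex. With $\Pi:=|1\rangle\langle1|$ we define, by one-sided derivatives,
\begin{equation}
\kappa_\pm(\beta):=\frac1d\,\partial^\pm_\beta p(\beta,0),\qquad
m^*(\beta):=\frac{\theta}{\theta-1}\Big(\partial_h^+p(\beta,h\Pi)\big|_{h=0}-\frac1\theta\Big).
\end{equation}
Thus $-\kappa_\pm$ is the energy per edge and $m^*$ is the spontaneous order parameter.

Finally we need the constants
\begin{equation}
\lc:=2\,\frac{\theta-1}{\theta-2}\log(\theta-1),\qquad s_{\mathrm c}:=\frac{\theta-2}{\theta-1},\qquad
\Delta:=\frac{\theta-1}{\theta}s_{\mathrm c}^2 .
\end{equation}
The inequalities $1-1/x<\log x<\frac12(x-1/x)$ at $x=\theta-1$ show that $2<\lc<\theta$. For $\lambda\geq\lc$ let $s(\lambda)$ be the largest solution of
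\[
s=\frac{1-\e^{-\lambda s}}{1+(\theta-1)\e^{-\lambda s}} .
\]
It increases continuously from $s(\lc)=s_{\mathrm c}$ to $1$ \cite{EW}. For $\lambda<\lc$ we put $s(\lambda):=s_{\mathrm c}$.

\begin{thrm}\label{thrm:main}
Let $\theta\geq3$ be an integer and let $\varepsilon>0$. There are $c=c(\theta)>0$ and $d_0=d_0(\theta,\varepsilon)$ such that for all $d\geq d_0$ and $u\in[0,\frac12]$ there is a $\bt=\bt(d,\theta,u)$ with $|2d\bt-\lc|\leq\varepsilon$ and the following properties.
\begin{enumerate}
\item For all $\beta\geq\bt$ we have $|m^*(\beta)-s(2d\beta)|\leq\varepsilon$. For all $\beta>\bt$,
\[
\liminf_{N\to\infty}\frac1{|\Lambda|}\sum_{x\in\Lambda}\PP_\beta[0\leftrightarrow x]\geq\frac{s(2d\beta)^2}{\theta+1}-\varepsilon .
\]
\item The energy jumps at $\bt$, with $|\kappa_+(\bt)-\kappa_-(\bt)-\Delta|\leq\varepsilon$.
\item For all $0<\beta<\bt$ we have $m^*(\beta)=0$ and
\[
\limsup_{N\to\infty}\PP_\beta[E^{0\to R}]\leq\e^{-cR}\qquad\text{for all integers }R\geq d^2 .
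\]
\end{enumerate}
\end{thrm}

Note that $c$ does not depend on $\beta$, so the correlation length stays bounded as $\beta\uparrow\bt$. The assumptions $\theta\in\mathbb N$ and $u\leq\frac12$ provide reflection positivity, and we make no claim without them.

The physically most relevant case is the following.

\begin{ex}\label{ex:spin1}
Let $\theta=3$ and represent the spin-1 matrices by $(S^j)_{ab}=-\mathrm i\epsilon_{jab}$. Then $S_x\cdot S_y=T_{xy}-Q_{xy}$ and $(S_x\cdot S_y)^2=1+Q_{xy}$. Up to a constant,
\[
H=-\sum_{\{x,y\}\in\mathcal E}\big(u\,S_x\cdot S_y+(S_x\cdot S_y)^2\big).
\]
Since $\Pi=1-(S^1)^2$, the quantity $m^*$ is the nematic order parameter. The two-point function of $(S^1)^2-\frac23$ equals $\frac29\PP_\beta[x\leftrightarrow y]$. It therefore decays exponentially below $\bt$ and has long-range order above $\bt$. As $d\to\infty$, we have $2d\bt\to4\log2\approx2.77$, the jump of $m^*$ tends to $\frac12$, and the jump of the energy per edge tends to $\frac16$.
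\end{ex}

For the comparison with trees, let $\sigma_R$ be the $\PP_\beta$-probability that the loop through $(0,0)$ reaches distance $R$. This is the quantity that defines the critical point in \cite{BU}.

\begin{cor}\label{cor:conj}
Let $\theta\geq3$ be an integer, $u\in[0,\frac12]$, and $d$ sufficiently large.
\begin{enumerate}
\item For $\beta>\bt$ we have $\inf_R\liminf_{N}\sigma_R>0$.
\item For $\beta<\bt$ we have $\lim_R\limsup_N\sigma_R=0$ and $\lim_N|\Lambda|^{-1}\sum_x\PP_\beta[0\leftrightarrow x]=0$.
\end{enumerate}
Moreover $\lim_{d\to\infty}2d\bt=\lc<\theta$. Hence (\ref{eq:conj}) fails for all $u\in[0,\frac12]$, whether $\beta_{\mathrm c}$ is defined through long loops, long-range order or $m^*$.
\end{cor}

\section{Proofs}

We write $\lambda:=2d\beta$ and $\lambda_0:=1/(2\theta)$. The letter $C$ denotes constants that depend only on $\theta$, and $(f,g):=\sum_xf_xg_x$.

We first bound the effect of a link on the weight, in Proposition \ref{prop:link} and Corollary \ref{cor:crude}. We then collect random walk estimates and the consequences of reflection positivity. These lead to the dichotomy of Lemma \ref{lem:dichotomy}, which defines $\bt$ and gives long loops above it. The absence of long loops rests on the path estimate of Lemma \ref{lem:paths}.

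Given $\omega$, colour the loops independently. A loop of length $\ell$ receives colour $1$ with probability
\[
q(\ell):=\e^{h\ell}/w(\ell)\geq1/\theta,
\]
and each of the colours $2,\dots,\theta$ with probability $1/w(\ell)$. We keep the notation $\PP_{\beta,h}$ and $\EE_{\beta,h}$ for the joint law and its expectation, and set
\[
\varphi_x:=\int_0^1\Big(\mathbf 1[(x,t)\text{ has colour }1]-\frac1\theta\Big)\dd t .
\]
The loop representation \cite[Section 3.2]{U} writes traces as sums over coloured loop configurations by means of the Trotter formula, in which diagonal operators act by multiplication. It gives, for $f\in\mathbb R^\Lambda$,
\begin{equation}\label{eq:rep1}
\EE_{\beta,h}\big[\e^{(f,\varphi)}\big]
=\frac{\Tr\exp\big(-\beta H+h\sum_x\Pi_x+\sum_xf_x(\Pi_x-\frac1\theta)\big)}{\Tr\exp\big(-\beta H+h\sum_x\Pi_x\big)},
\end{equation}
and, for real symmetric $F$ with $\tr F=0$,
\begin{equation}\label{eq:rep2}
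\langle F_x\rangle_{\beta,0}=0,\qquad\langle F_xF_y\rangle_{\beta,0}=\frac{\tr F^2}{\theta}\,\PP_\beta[x\leftrightarrow y].
\end{equation}
For (\ref{eq:rep2}) one first diagonalises $F$, using $O(\theta)$ invariance.

The next statement is the observation behind \cite[Proposition 5]{BEL}, with a field included.

\begin{prop}\label{prop:link}
Adding a link multiplies $\mathcal W$ by at most $\theta$. If its end points lie on different loops, one of which has length $\ell$, the factor is at most $q(\ell)$.
\end{prop}
\begin{proof}
Put $a=\e^{h\ell}\geq1$ and $b=\e^{h\ell'}\geq1$. A link between different loops of lengths $\ell$ and $\ell'$ merges them, which gives the factor
\[
\frac{\theta-1+ab}{(\theta-1+a)(\theta-1+b)}\leq\frac{a}{\theta-1+a}=q(\ell)\leq1 .
\]
A link with both end points on one loop either rewires it, leaving $\mathcal W$ unchanged, or splits it into loops of some lengths $\ell$ and $\ell'$. In the latter case the factor is at most $\theta$, because
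\[
\theta w(\ell+\ell')-w(\ell)w(\ell')=(\theta-1)(a-1)(b-1)\geq0 .\qedhere
\]
\end{proof}

By the Mecke formula, the $\PP_{\beta,h}$-expected number of $n$-tuples of distinct links on given edges $e_1,\dots,e_n$ equals
\begin{equation}\label{eq:mecke}
\beta^n\,\EE_{\beta,h}\int\frac{\mathcal W(\omega\cup\{\zeta_1,\dots,\zeta_n\})}{\mathcal W(\omega)}\,\dd\zeta_1\cdots\dd\zeta_n .
\end{equation}
Here $\dd\zeta_i$ is the law of a link on $e_i$ that has a uniform time $t_i$ and is a cross with probability $u$.

\begin{cor}\label{cor:crude}
The probability that $n$ given distinct edges all carry links is at most $(\beta\theta)^n$. If $L_U$ is the number of loops that visit $U\subseteq\Lambda$, then
\[
\EE_{\beta,h}\big[\theta^{L_U}\big]\leq\big(\theta\e^{\theta^3\lambda}\big)^{|U|}.
\]
\end{cor}
\begin{proof}
By Proposition \ref{prop:link}, the expression (\ref{eq:mecke}) is at most $(\beta\theta)^n$. This is the first claim. It also shows that the number $M$ of links on edges meeting $U$ satisfies $\EE_{\beta,h}\binom Mn\leq(\theta\lambda|U|)^n/n!$. These links cut the circles over $U$ into at most $|U|+2M$ pieces, so $L_U\leq|U|+2M$. Now use $\theta^{2M}=\sum_n(\theta^2-1)^n\binom Mn$.
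\end{proof}

Let $P$ be the transition matrix of simple random walk, on $\Lambda$ or on $\Z^d$, and let $\hat P(\xi):=\frac1d\sum_i\cos\xi_i$. On $\Z^d$ put $G:=\sum_{j\geq0}P^j$ and $G_2:=PGP=\sum_{j\geq2}P^j$. Integrals over $\xi$ refer to the uniform probability measure on $[-\pi,\pi]^d$. We will use the standard fact that for continuous periodic $g$,
\begin{equation}\label{eq:riemann}
\frac1{|\Lambda|}\sum_{\xi\in\frac{2\pi}N\Lambda\setminus\{0\}}\frac{g(\xi)}{1-\hat P(\xi)}\longrightarrow\int\frac{g}{1-\hat P}\qquad(N\to\infty).
\end{equation}

\begin{prop}\label{prop:green}
For all $d\geq5$ and $x\neq y$,
\[
\int\frac{|\hat P|}{1-\hat P}\leq\frac C{\sqrt d},\qquad G_2(x,x)\leq\frac Cd,\qquad
G_2(x,y)\leq C\min\Big\{\frac1{d^2},\frac d{|x-y|^3}\Big\}.
\]
\end{prop}
\begin{proof}
The function $1-\hat P$ is the average of its five-dimensional analogues over all choices of five coordinates. So $\int(1-\hat P)^{-2}\leq C$ by Jensen's inequality. As $\hat P$ is an average of $d$ independent, centred, bounded variables, $\int\hat P^2\leq C/d$ and $\int\hat P^8\leq C/d^4$. The Cauchy--Schwarz inequality gives the first claim, and also, for all $x$ and $y$,
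\[
\sum_{j\geq4}P^j(x,y)\leq\int\frac{\hat P^4}{1-\hat P}\leq\frac C{d^2}.
\]
Counting paths gives $P^2(x,x)=1/(2d)$, $P^3(x,y)\leq3/(2d)^2$, and $P^2(x,y)\leq2/(2d)^2$ for $x\neq y$.

It remains to prove the decay in $|x-y|$. Project the walk onto five coordinates, among them one that attains $|x-y|$. The result is a simple random walk on $\Z^5$ which moves with probability $5/d$ in each step. Its Green function at distance $r$ is at most $Cd\,r^{-3}$, and it bounds $G(x,y)$ from above.
\end{proof}

For $a<b$ let $A^{ab}:=(|a\rangle\langle b|+|b\rangle\langle a|)/\sqrt2$ and $B^{ab}:=(|a\rangle\langle b|-|b\rangle\langle a|)/\sqrt2$. The matrices $|a\rangle\langle a|$ and $A^{ab}$ form an orthonormal basis $\mathcal B$ of the real symmetric matrices, and
\begin{equation}\label{eq:K}
K=\sum_{F\in\mathcal B}F\otimes F+(1-2u)\sum_{a<b}B^{ab}\otimes B^{ab}.
\end{equation}
All matrices here are real and all coefficients are non-negative. This yields Gaussian domination. The argument is that of \cite{DLS}; we include it because we need a uniform field $W$.

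\begin{prop}\label{prop:gauss}
Let $W$ be real symmetric, $F\in\mathcal B$, and $f\in\mathbb R^\Lambda$ with $\sum_xf_x=0$. Then
\[
\frac{\Tr\exp(-\beta H+\sum_xW_x+\sum_xf_xF_x)}{\Tr\exp(-\beta H+\sum_xW_x)}\leq\exp\Big(\frac{(f,(1-P)^{-1}f)}{2\lambda}\Big).
\]
\end{prop}
\begin{proof}
For $v\in\mathbb R^\Lambda$ set
\[
Z(v):=\Tr\exp\Big(\sum_xW_x+\beta\sum_{\{x,y\}\in\mathcal E}\Big[K_{xy}-(v_x-v_y)(F_x-F_y)-\tfrac12(v_x-v_y)^2\Big]\Big).
\]
The claim is the inequality $Z(v)\leq Z(0)$ for $v=-\lambda^{-1}(1-P)^{-1}f$. The square bracket is obtained from (\ref{eq:K}) by replacing $F_xF_y$ with $(F_x+v_x)(F_y+v_y)$ and subtracting the one-site terms $v_zF_z+\frac12v_z^2$ for $z=x,y$.

Cut the torus into two halves by a pair of planes that bisect edges, and identify the halves by reflection. The exponent takes the form $X\otimes1+1\otimes Y+\sum_iX_i\otimes Y_i$ with real matrices. Here $X,X_i$ depend on $v$ in one half, and $Y,Y_i$ depend in the same way on $v$ in the other half. Hence
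\[
Z(v)=\lim_{n\to\infty}\Tr\Big[\big(\e^{X/n}\otimes\e^{Y/n}\big)\Big(1+\frac1n\sum_iX_i\otimes Y_i\Big)\Big]^n .
\]
Expanding the power gives a sum of products of two real traces. By Cauchy--Schwarz, $Z(v)^2\leq Z(v^+)Z(v^-)$, where $v^\pm$ are the reflection symmetric functions that agree with $v$ on one of the halves.

The function $Z$ depends only on the gradient of $v$ and vanishes as the gradient tends to infinity, so it has a maximiser. Choose one with the fewest edges on which $v_x\neq v_y$. If there were such an edge, we could cut through it. Both $v^+$ and $v^-$ would be maximisers, and one of them would have fewer such edges. So the chosen maximiser is constant.
\end{proof}

To pass to ordinary correlations we use the Falk--Bruch inequality; see \cite{DLS} and \cite[Section 3.2]{U}. It states that for Hermitian matrices $\mathcal H$ and $X$, in the state proportional to $\e^{-\mathcal H}$,
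\begin{equation}\label{eq:FB}
\langle X^2\rangle-\langle X\rangle^2\leq\chi+\tfrac12\sqrt{\chi\,\langle[X,[\mathcal H,X]]\rangle},\qquad
\chi:=\partial_t^2\log\Tr\e^{-\mathcal H+tX}\big|_{t=0}.
\end{equation}
We apply it with $\mathcal H=\beta H-\sum_xW_x$ and $X=\sum_xf_xF_x$, where the operator norms $\|W\|$ and $\|F\|$ are at most $1$. Since $\|K\|\leq\theta$,
\begin{equation}\label{eq:comm}
\|[X,[\mathcal H,X]]\|\leq4\beta\theta\sum_{\{x,y\}\in\mathcal E}(|f_x|+|f_y|)^2+4(f,f)\leq(8\theta\lambda+4)(f,f).
\end{equation}
A bar denotes the average over $\Lambda$, as in $\bar F:=|\Lambda|^{-1}\sum_xF_x$.

\begin{cor}\label{cor:IR}
Let $\lambda\geq\lambda_0$, $\|W\|\leq1$ and $F\in\mathcal B$, and let $y$ be a neighbour of $0$. Then
\[
\limsup_{N\to\infty}\big|\langle F_0F_y\rangle_{\beta,W}-\langle\bar F^2\rangle_{\beta,W}\big|\leq Cd^{-1/2}.
\]
\end{cor}
\begin{proof}
The matrix $\langle F_xF_z\rangle_{\beta,W}$ is real, symmetric, translation invariant and positive semi-definite. Let $\hat\Gamma(\xi)$ be its eigenvalues. For $\xi\neq0$ take $f_x$ proportional to $\cos(\xi\cdot x)$ with $(f,f)=1$. Then $\langle X\rangle=0$ and $\langle X^2\rangle=\hat\Gamma(\xi)$. Expanding Proposition \ref{prop:gauss} to second order gives $\chi\leq1/(\lambda(1-\hat P(\xi)))$. From (\ref{eq:FB}), (\ref{eq:comm}) and $1/\lambda\leq2\theta$ we get
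\[
0\leq\hat\Gamma(\xi)\leq\frac{2\theta}{1-\hat P(\xi)}+2\sqrt{\frac{\theta}{1-\hat P(\xi)}}\leq\frac{4\theta}{1-\hat P(\xi)} .
\]
By lattice symmetry $\langle F_0F_y\rangle=|\Lambda|^{-1}\sum_\xi\hat P(\xi)\hat\Gamma(\xi)$, and the term $\xi=0$ equals $\langle\bar F^2\rangle$. The claim follows from (\ref{eq:riemann}) and Proposition \ref{prop:green}.
\end{proof}

\subsection{Occurrence of long loops}\label{sec:long}

The last sum in (\ref{eq:K}) is controlled by the following remark. If $W$ is diagonal, then $-\beta H+\sum_xW_x$ has non-negative off-diagonal entries in the product basis, so its exponential has non-negative entries. The matrices $A^{ab}\otimes A^{ab}\pm B^{ab}\otimes B^{ab}$ have non-negative entries too. Therefore
\begin{equation}\label{eq:BA}
\big|\langle B^{ab}_xB^{ab}_y\rangle_{\beta,W}\big|\leq\langle A^{ab}_xA^{ab}_y\rangle_{\beta,W}\qquad(x\neq y,\ W\text{ diagonal}).
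\end{equation}
Following \cite{BC}, we now compare the derivatives of $p$ with the maximisers of
\[
\Phi_\lambda(m):=\frac\lambda2\tr m^2-\tr(m\log m),
\]
where $m$ ranges over the real symmetric $\theta\times\theta$ density matrices.

\begin{lem}\label{lem:S}
For $\lambda>\lambda_0$ there is a non-empty compact set $\mathcal S(\beta)$ of pairs $(\kappa,m)$ such that
\begin{equation}\label{eq:S1}
\kappa_-(\beta)=\min_{\mathcal S(\beta)}\kappa,\qquad\kappa_+(\beta)=\max_{\mathcal S(\beta)}\kappa,\qquad
\partial_h^+p(\beta,h\Pi)\big|_{h=0}=\max_{\mathcal S(\beta)}\|m\|,
\end{equation}
and every pair in $\mathcal S(\beta)$ satisfies
\begin{equation}\label{eq:S2}
|\kappa-\tr m^2|\leq Cd^{-1/2},\qquad\Phi_\lambda(m)\geq\max\Phi_\lambda-C\lambda d^{-1/2}.
\end{equation}
\end{lem}
\begin{proof}
Consider points $(\beta,W)$ with $\lambda>\lambda_0$ and $\|W\|<1$. Call such a point \emph{regular} if $p$ is differentiable there and, for every real symmetric $F$, the variance of $\bar F$ tends to $0$ as $N\to\infty$. Regularity is preserved when $W$ is conjugated by an orthogonal matrix.

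We claim that almost every point is regular. Differentiability almost everywhere follows from convexity. The derivatives of $p_\Lambda$ in the directions $F\in\mathcal B$ are bounded by $1$. So the integral of the Laplacian $\nabla_W^2p_\Lambda\geq0$ over any cube is bounded uniformly in $N$. Since $\sum_N|\Lambda|^{-1}<\infty$, we have $|\Lambda|^{-1}\nabla_W^2p_\Lambda\to0$ almost everywhere. For $X=\bar F$ with $\tr F^2=1$, the quantity $\chi$ in (\ref{eq:FB}) is at most $|\Lambda|^{-1}\nabla_W^2p_\Lambda$. Together with (\ref{eq:comm}) this proves the claim.

At a regular point put $\kappa:=d^{-1}\partial_\beta p$ and $m:=\nabla_Wp$. Let $y$ be a neighbour of $0$. By convexity, $\kappa$ is the limit of $\langle K_{0y}\rangle_{\beta,W}$, and $m$ is the limit of the one-site density matrices $m_\Lambda$, which are real. We show that
\begin{equation}\label{eq:reg1}
|\kappa-\tr m^2|\leq Cd^{-1/2}.
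\end{equation}
By $O(\theta)$ invariance we may assume that $W$ is diagonal. The state is then invariant under the matrices $\operatorname{diag}(\pm1,\dots,\pm1)$, so $m$ is diagonal as well. Regularity and Corollary \ref{cor:IR} give
\[
\limsup_{N\to\infty}\big|\langle F_0F_y\rangle_{\beta,W}-(\tr mF)^2\big|\leq Cd^{-1/2}\qquad(F\in\mathcal B).
\]
As $\sum_{F\in\mathcal B}(\tr mF)^2=\tr m^2$, the first sum in (\ref{eq:K}) contributes $\tr m^2$ to $\kappa$, up to an error $Cd^{-1/2}$. As $\tr mA^{ab}=0$, the second sum contributes at most $Cd^{-1/2}$ in absolute value, by (\ref{eq:BA}). This proves (\ref{eq:reg1}).

Subadditivity of the von Neumann entropy gives
\[
p_\Lambda\leq\frac\lambda2\langle K_{0y}\rangle_{\beta,W}+\tr(Wm_\Lambda)-\tr(m_\Lambda\log m_\Lambda).
\]
In a product state built from a real symmetric density matrix $m'$, both $T$ and $Q$ have expectation $\tr m'^2$. The Gibbs variational principle therefore gives $p_\Lambda\geq\Phi_\lambda(m')+\tr(Wm')$. Combining the two bounds with (\ref{eq:reg1}), we obtain
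\begin{equation}\label{eq:reg2}
\Phi_\lambda(m)\geq\max\Phi_\lambda-C\lambda d^{-1/2}-2\|W\|.
\end{equation}

Now let $\mathcal S(\beta)$ be the set of all limits of $(\kappa,m)$ along sequences of regular points converging to $z:=(\beta,0)$. It is non-empty and compact, and (\ref{eq:S2}) follows from (\ref{eq:reg1}) and (\ref{eq:reg2}). For each of its elements, $(d\kappa,m)$ is a subgradient of $p$ at $z$. So its scalar product with a direction $v$ is at most the directional derivative $p'(z;v)$.

Equality holds for some element. Indeed, choose regular points $z_j=z+v/j+O(j^{-2})$. Convexity gives
\[
\nabla p(z_j)\cdot j(z_j-z)\geq j\big(p(z_j)-p(z)\big),
\]
and the right-hand side tends to $p'(z;v)$ because $p$ is Lipschitz. Any limit point of $\nabla p(z_j)$ will do. The directions $v=(\pm1,0)$ give the first two identities in (\ref{eq:S1}). The direction $v=(0,\Pi)$ gives $\max_{\mathcal S(\beta)}m_{11}$. This equals $\max_{\mathcal S(\beta)}\|m\|$, since $\mathcal S(\beta)$ is invariant under orthogonal conjugation of $m$.
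\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $\delta>0$ and let $d$ be large enough, depending on $\theta$ and $\delta$. For all $\lambda>\lambda_0$, every $(\kappa,m)\in\mathcal S(\beta)$ is of one of the following types.
\begin{itemize}
\item[\textnormal{(D)}] $\lambda\leq\lc+\delta$, and both $\kappa$ and $\|m\|$ are within $\delta$ of $\frac1\theta$.
\item[\textnormal{(O)}] $\lambda\geq\lc-\delta$, $\kappa$ is within $\delta$ of $\frac1\theta+\frac{\theta-1}\theta s(\lambda)^2$, and $\|m\|$ is within $\delta$ of $\frac1\theta+\frac{\theta-1}\theta s(\lambda)$.
\end{itemize}
\end{lem}
\begin{proof}
As a function of the eigenvalues of $m$, $\Phi_\lambda$ is the variational functional of the mean-field Potts model with $\theta$ states. Its maximisers are known \cite{EW,CET}. For $\lambda<\lc$ the only one is the uniform vector. For $\lambda>\lc$ they are the permutations of
\[
\tfrac1\theta\big(1+(\theta-1)s,\,1-s,\dots,1-s\big),\qquad s=s(\lambda).
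\]
For $\lambda=\lc$ they are the vectors of both kinds. Those of the second kind have $\tr m^2=\frac1\theta+\frac{\theta-1}\theta s^2$ and $\|m\|=\frac1\theta+\frac{\theta-1}\theta s$.

Since $\max\Phi_\lambda\geq\lambda/2$ and the entropy is at most $\log\theta$, (\ref{eq:S2}) implies
\[
1\geq\|m\|\geq\tr m^2\geq1-\frac{2\log\theta}\lambda-Cd^{-1/2}.
\]
As $s(\lambda)\to1$, there is a $\lambda_1=\lambda_1(\theta,\delta)$ such that (O) holds for all $\lambda\geq\lambda_1$ and all large $d$.

On the compact set of all $(\lambda,m)$ with $\lambda\in[\lambda_0,\lambda_1]$, the function $\max\Phi_\lambda-\Phi_\lambda(m)$ is continuous. By (\ref{eq:S2}), the distance of our pair $(\lambda,m)$ from the zero set of this function tends to $0$ as $d\to\infty$, uniformly in all other parameters. The claim follows from the list of maximisers, the continuity of $s$ and the first bound in (\ref{eq:S2}).
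\end{proof}

From now on $\delta$ is small, depending on $\theta$ and $\varepsilon$, and $d$ is so large that Lemma \ref{lem:dichotomy} applies. In particular we assume $\delta<\Delta/4$ and $\delta<(\theta-\lc)/2$. Then $\kappa<\frac1\theta+\frac\Delta2$ for type (D) and $\kappa>\frac1\theta+\frac\Delta2$ for type (O), and the same holds for $\|m\|$. We define
\begin{equation}
\bt:=\inf\Big\{\beta>\frac{\lambda_0}{2d}:\ \kappa_+(\beta)>\frac1\theta+\frac\Delta2\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thrm:main}, parts 1 and 2]
Only type (D) occurs for $\lambda_0<\lambda<\lc-\delta$, and only type (O) for $\lambda>\lc+\delta$. So $|2d\bt-\lc|\leq\delta$. By convexity, $\kappa_+$ is non-decreasing and right-continuous, with left limits $\kappa_-$. Hence
\[
\kappa_-(\bt)\leq\frac1\theta+\frac\Delta2\leq\kappa_+(\bt).
\]
In (\ref{eq:S1}), therefore, $\kappa_-(\bt)$ is attained by a pair of type (D) and $\kappa_+(\bt)$ by a pair of type (O). Their difference is within $2\delta$ of $\frac{\theta-1}\theta s(2d\bt)^2$. Since $s$ is continuous, this proves part 2.

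For $\beta\geq\bt$ the pair attaining $\kappa_+(\beta)$ has type (O). Then so has the pair that maximises $\|m\|$, and (\ref{eq:S1}) gives $|m^*(\beta)-s(\lambda)|\leq2\delta$.

Let $\beta>\bt$ and let $y$ be a neighbour of $0$. As $\kappa_-(\beta)\geq\kappa_+(\bt)$, the pair attaining $\kappa_-(\beta)$ has type (O). By convexity,
\[
\liminf_{N\to\infty}\langle K_{0y}\rangle_{\beta,0}\geq\kappa_-(\beta)\geq\frac1\theta+\frac{\theta-1}\theta s(\lambda)^2-\delta .
\]
On the other hand, (\ref{eq:rep2}) shows that the diagonal matrices in (\ref{eq:K}) together contribute $\frac1\theta+\frac{\theta-1}\theta\PP_\beta[0\leftrightarrow y]$. By (\ref{eq:rep2}) and (\ref{eq:BA}), each of the other $\theta(\theta-1)$ terms contributes at most $\frac1\theta\PP_\beta[0\leftrightarrow y]$. Thus
\[
\langle K_{0y}\rangle_{\beta,0}\leq\frac1\theta+\frac{\theta^2-1}\theta\,\PP_\beta[0\leftrightarrow y],
\]
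and $\liminf_N\PP_\beta[0\leftrightarrow y]\geq s(\lambda)^2/(\theta+1)-\delta$. Finally, Corollary \ref{cor:IR} with $F=A^{12}$ and (\ref{eq:rep2}) give
\[
\limsup_{N\to\infty}\Big|\PP_\beta[0\leftrightarrow y]-\frac1{|\Lambda|}\sum_x\PP_\beta[0\leftrightarrow x]\Big|\leq Cd^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Absence of long loops}

Throughout this subsection $\beta<\bt$. By our choice of $\delta$,
\begin{equation}\label{eq:c1}
\frac\lambda\theta\leq\frac{\lc+\theta}{2\theta}=:\e^{-2c_1}<1 .
\end{equation}
Let $\psi(h):=p(\beta,h\Pi)-h/\theta$. We begin with an exponential moment bound for the colours.

\begin{lem}\label{lem:moment}
Let $\lambda>\lambda_0$. There is an $h_0>0$, which may depend on $\beta$, $u$ and $d$, such that for all $h\in[0,h_0]$ and all finitely supported $f:\Z^d\to[0,\infty)$,
\[
\limsup_{N\to\infty}\EE_{\beta,h}\big[\e^{(f,\varphi)}\big]\leq\exp\Big(3\delta\sum_xf_x+\theta\,(f,Gf)\Big).
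\]
\end{lem}
\begin{proof}
As $\kappa_+(\beta)\leq\frac1\theta+\frac\Delta2$, all pairs in $\mathcal S(\beta)$ have type (D). So $\partial^+\psi(0)\leq\delta$ by (\ref{eq:S1}). By right-continuity we can choose $h_0>0$ with $\partial^+\psi(2h_0)\leq2\delta$. For $h\leq h_0$, (\ref{eq:rep1}) yields
\[
\lim_{N\to\infty}\frac1{|\Lambda|}\log\EE_{\beta,h}\big[\e^{h_0|\Lambda|\bar\varphi}\big]=\psi(h+h_0)-\psi(h)\leq2\delta h_0 .
\]
Markov's inequality shows that $\PP_{\beta,h}[\bar\varphi>3\delta]\to0$. Since $(f,\varphi)=(f-\bar f,\varphi)+\bar\varphi\sum_xf_x$ and $\varphi_x\leq1$,
\[
\EE_{\beta,h}\big[\e^{(f,\varphi)}\big]\leq\e^{3\delta\sum_xf_x}\,\EE_{\beta,h}\big[\e^{(f-\bar f,\varphi)}\big]+\e^{\sum_xf_x}\,\PP_{\beta,h}[\bar\varphi>3\delta].
\]
By (\ref{eq:rep1}), Proposition \ref{prop:gauss} and $1/(2\lambda)\leq\theta$, the expectation on the right is at most $\exp(\theta(f-\bar f,(1-P)^{-1}(f-\bar f)))$. The quadratic form converges to $(f,Gf)$ by (\ref{eq:riemann}).
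\end{proof}

For $\lambda\leq\lambda_0$ we put $h_0:=1$. Lemma \ref{lem:moment} is useful only when the support of $f$ is thinly spread, which a long path need not be. We therefore work with many short, well separated paths. Let
\[
k:=\lceil d^{3/2}\rceil,\qquad g_j:=k\lceil(3/2)^j\rceil\quad(j\geq0).
\]
A \emph{$J$-family} is a collection of self-avoiding $k$-step paths in $\Z^d$, indexed by the words in $\{0,1\}^J$, with the following property: if the longest common prefix of two distinct words has length $J-1-j$, then their paths are at distance at least $g_j$. For a given word and $0\leq j<J$, exactly $2^j$ words are in this relation to it. The family is \emph{open} if all its paths are.

\begin{lem}\label{lem:paths}
Let $\delta$ be small enough and $d$ large enough, depending on $\theta$. For all $h\in[0,h_0]$, all $J\geq0$ and every choice of $2^J$ starting points,
\[
\limsup_{N\to\infty}\PP_{\beta,h}[\text{some $J$-family with these starting points is open}]\leq\e^{-c_1k2^J}.
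\]
\end{lem}
\begin{proof}
Let $n:=k2^J$, denote the event by $\mathcal O$, and drop the indices $\beta,h$. There are at most $(2d)^n$ families. If $\lambda\leq\lambda_0$, Corollary \ref{cor:crude} gives $\PP[\mathcal O]\leq(\lambda\theta)^n\leq2^{-n}\leq\e^{-c_1n}$. So assume $\lambda>\lambda_0$.

\emph{Inserting the links.} For $U\subseteq\Lambda$ let $b_U(y,t):=1-1/\theta$ if the loop of $\omega$ through $(y,t)$ visits $U$. Otherwise let $b_U(y,t):=q(\ell)-1/\theta$, where $\ell$ is the length of that loop. Put $b_U(y):=\int_0^1b_U(y,t)\,\dd t$. This number lies in $[0,1]$, it is non-decreasing in $U$, and
\begin{equation}\label{eq:b}
b_U(y)=\EE\big[\varphi_y\,\big|\,\omega,\ \text{all loops visiting $U$ have colour }1\big].
\end{equation}
List the steps of a family, path after path, as $(x_1,y_1),\dots,(x_n,y_n)$, and let
\[
U_i:=\{x_1,\dots,x_i\}\cup\{y_1,\dots,y_{i-1}\}.
\]
In (\ref{eq:mecke}) we add the links in this order. Suppose that the loop of $\omega$ through $(y_i,t_i)$ does not visit $U_i$. Then it is untouched by the first $i-1$ links and does not contain $(x_i,t_i)$. By Proposition \ref{prop:link}, the $i$th link contributes a factor of at most $q(\ell)$. In the opposite case it contributes at most $\theta$. With $\alpha:=\theta(\theta+1)$, both bounds are at most $\theta^{-1}(1+\alpha b_{U_i}(y_i,t_i))$.

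We integrate over the times and sum over the families. Let $\mathbf E$ be the expectation for independent $k$-step simple random walks from the given starting points, and let $\mathcal A$ be the event that they form a $J$-family. With $a_i:=b_{U_i}(y_i)$ we obtain
\begin{equation}\label{eq:first}
\PP[\mathcal O]\leq\Big(\frac\lambda\theta\Big)^n\,\EE\,\mathbf E\Big[\mathbf 1_{\mathcal A}\prod_{i=1}^n(1+\alpha a_i)\Big].
\end{equation}

\emph{Averaging over the next step.} Fix $\omega$. The first $i-1$ steps determine $x_i$ and $U_i$. Given these steps, $a_i$ has conditional mean $r_i:=\sum_yP(x_i,y)b_{U_i}(y)$. With $\alpha':=\alpha^2+2\alpha$ we have $(1+\alpha a_i)^2\leq1+\alpha'a_i$. Successive conditioning gives
\[
\mathbf E\Big[\prod_{i=1}^n(1+\alpha a_i)^2\e^{-\alpha'r_i}\Big]\leq1 .
\]
For a $J$-family with vertex set $U$, define
\[
f_y:=\sum_{i=1}^nP(x_i,y),\qquad Y:=\sum_yf_y\,b_U(y)\geq\sum_{i=1}^nr_i .
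\]
The Cauchy--Schwarz inequality turns (\ref{eq:first}) into
\begin{equation}\label{eq:second}
\PP[\mathcal O]\leq\Big(\frac\lambda\theta\Big)^n\max\big(\EE[\e^{\alpha'Y}]\big)^{1/2}.
\end{equation}
The maximum is over the $J$-families with the given starting points, a finite set that does not depend on $N$.

\emph{Colouring the loops that meet the family.} Fix such a family and let $\tau:=d^{1/4}$. We may assume $\tau\geq\alpha'$. Given $\omega$, all loops visiting $U$ have colour $1$ with probability at least $\theta^{-L_U}$. By (\ref{eq:b}) and Jensen's inequality,
\[
\EE\big[\e^{2\tau(f,\varphi)}\,\big|\,\omega\big]\geq\theta^{-L_U}\e^{2\tau Y}.
\]
Another application of Cauchy--Schwarz gives
\begin{equation}\label{eq:third}
\EE\big[\e^{\tau Y}\big]^2\leq\EE\big[\theta^{L_U}\big]\,\EE\big[\e^{2\tau(f,\varphi)}\big].
\end{equation}
Since $|U|\leq2n$ and $\lambda\leq\theta$, the first factor is at most $\e^{Cn}$ by Corollary \ref{cor:crude}. For the second factor note that $\sum_yf_y=n$ and that the $x_i$ are distinct. Proposition \ref{prop:green} yields
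\[
(f,Gf)=\sum_{i,i'}G_2(x_i,x_{i'})\leq Cn\Big(\frac1d+\frac k{d^2}+\sum_{j\geq0}\frac{2^jk\,d}{g_j^3}\Big)\leq Cnd^{-1/2}.
\]
As $\tau^2d^{-1/2}=1$, Lemma \ref{lem:moment} and (\ref{eq:third}) show that $\limsup_N\EE[\e^{\tau Y}]\leq\e^{(3\delta\tau+C)n}$. By Jensen's inequality,
\[
\limsup_{N\to\infty}\EE\big[\e^{\alpha'Y}\big]\leq\exp\big(\alpha'(3\delta+Cd^{-1/4})n\big)\leq\e^{2c_1n}
\]
for small $\delta$ and large $d$. Inserting this and (\ref{eq:c1}) into (\ref{eq:second}) proves the lemma.
\end{proof}

It remains to find a family inside every long open path.

\begin{proof}[Proof of Theorem \ref{thrm:main}, part 3]
Let $R_0:=k$ and $R_{J+1}:=2R_J+g_J$. Then
\[
R_J\leq2^J\Big(k+\sum_{j\geq0}2^{-j-1}g_j\Big)\leq4k2^J.
\]
We define sets $\mathcal Z_J(x)$ of $2^J$-tuples of points recursively. Let $\mathcal Z_0(x):=\{(x)\}$. Let $\mathcal Z_{J+1}(x)$ consist of all concatenations of a tuple in $\mathcal Z_J(x)$ with a tuple in $\mathcal Z_J(y)$, where $|y-x|=R_{J+1}$. Then $|\mathcal Z_{J+1}|\leq(2R_{J+1}+1)^d|\mathcal Z_J|^2$. For large $d$ it follows that
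\begin{equation}\label{eq:entropy}
2^{-J}\log|\mathcal Z_J|\leq d\sum_{j\geq1}2^{-j}\log(9k2^j)=d\log(36k)\leq\tfrac12c_1k .
\end{equation}

We claim that every self-avoiding path from $x$ to distance $R_J$ contains a $J$-family of subpaths, possibly reversed, whose tuple of starting points lies in $\mathcal Z_J(x)$. For $J=0$ take the first $k$ steps. For the induction step, stop the path at its first vertex $y$ with $|y-x|=R_{J+1}$. Follow it from $x$ until it first reaches distance $R_J$ from $x$, and follow it backwards from $y$ until it first reaches distance $R_J$ from $y$. These two pieces are at distance at least $R_{J+1}-2R_J=g_J$, and each contains a $J$-family. Prefixing their words with $0$ and $1$, respectively, gives the required $(J+1)$-family.

Let $R\geq d^2$, so that $R\geq4k$ for large $d$. Choose the largest $J$ with $4k2^J\leq R$. Then $R_J\leq R$ and $k2^J>R/8$. By the claim, Lemma \ref{lem:paths} and (\ref{eq:entropy}), we have for all $h\in[0,h_0]$
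\begin{equation}\label{eq:decay}
\limsup_{N\to\infty}\PP_{\beta,h}[E^{0\to R}]\leq|\mathcal Z_J|\,\e^{-c_1k2^J}\leq\e^{-cR},\qquad c:=c_1/16 .
\end{equation}
The case $h=0$ is the asserted decay.

Finally we show that $m^*(\beta)=0$. We have $0\leq q(\ell)-1/\theta\leq\min\{1,h\ell\}$. Outside $E^{0\to R}$, every loop visiting $0$ has length at most $(2R+1)^d$. By (\ref{eq:rep1}) and translation invariance,
\[
0\leq\partial_hp_\Lambda(\beta,h\Pi)-\frac1\theta=\EE_{\beta,h}[\varphi_0]\leq h(2R+1)^d+\PP_{\beta,h}[E^{0\to R}].
\]
Convexity and (\ref{eq:decay}) give $0\leq\partial^+\psi(0)\leq h(2R+1)^d+\e^{-cR}$ for $0<h\leq h_0$. Now let $h\downarrow0$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
For $|x|\geq R$ we have $\PP_\beta[0\leftrightarrow x]\leq\sigma_R\leq\PP_\beta[E^{0\to R}]$. For fixed $R$, the vertices with $|x|<R$ form a vanishing fraction of $\Lambda$. Both parts therefore follow from Theorem \ref{thrm:main} with $\varepsilon<s_{\mathrm c}^2/(\theta+1)$. The definition of $\bt$ does not involve $\varepsilon$, so $2d\bt\to\lc$. For $\theta=3$ this limit is $4\log2$, whereas (\ref{eq:conj}) predicts $3$.
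\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman and B. Nachtergaele. Geometric aspects of quantum spin states. \emph{Comm. Math. Phys.} 164 (1994), 17--63.

\bibitem{A} O. Angel. Random infinite permutations and the cyclic time random walk. \emph{Discrete Math. Theor. Comput. Sci. Proc.} AC (2003), 9--16.

\bibitem{BEL} V. Betz, J. Ehlert and B. Lees. Phase transition for loop representations of quantum spin systems on trees. arXiv:1804.00860 (2018).

\bibitem{BK} V. Betz et al. Improved bounds for connection probabilities in random loop models. Preprint (2025).

\bibitem{BC} M. Biskup and L. Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. \emph{Comm. Math. Phys.} 238 (2003), 53--93.

\bibitem{BCC} M. Biskup, L. Chayes and N. Crawford. Mean-field driven first-order phase transitions in systems with long-range interactions. \emph{J. Stat. Phys.} 122 (2006), 1139--1193.

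\bibitem{BCS} M. Biskup, L. Chayes and S. Starr. Quantum spin systems at positive temperature. \emph{Comm. Math. Phys.} 269 (2007), 611--657.

\bibitem{B} J. E. Bj\"ornberg. The free energy in a class of quantum spin systems and interchange processes. \emph{J. Math. Phys.} 57 (2016), 073303.

\bibitem{BU} J. E. Bj\"ornberg and D. Ueltschi. Critical temperature of Heisenberg models on regular trees, via random loops. arXiv:1803.11430 (2018).

\bibitem{CET} M. Costeniuc, R. S. Ellis and H. Touchette. Complete analysis of phase transitions and ensemble equivalence for the Curie--Weiss--Potts model. \emph{J. Math. Phys.} 46 (2005), 063301.

\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.} 18 (1978), 335--383.

\bibitem{ES} D. Elboim and A. Sly. Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023 (2022).

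\bibitem{EW} R. S. Ellis and K. Wang. Limit theorems for the empirical vector of the Curie--Weiss--Potts model. \emph{Stochastic Process. Appl.} 35 (1990), 59--79.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976), 79--95.

\bibitem{GUW} C. Goldschmidt, D. Ueltschi and P. Windridge. Quantum Heisenberg models and their probabilistic representations. \emph{Contemp. Math.} 552 (2011), 177--224.

\bibitem{H} A. Hammond. Sharp phase transition in the random stirring model on trees. \emph{Probab. Theory Related Fields} 161 (2015), 429--448.

\bibitem{O} OpenAI. Spontaneous magnetization in the quantum Heisenberg ferromagnet. Preprint, github.com/openai/math (2026).

\bibitem{PR} S. Popov and B. R\'ath. On decoupling inequalities and percolation of excursion sets of the Gaussian free field. \emph{J. Stat. Phys.} 159 (2015), 312--320.

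\bibitem{R} B. R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20 (2015), no. 3.

\bibitem{S} O. Schramm. Compositions of random transpositions. \emph{Israel J. Math.} 147 (2005), 221--243.

\bibitem{T} B. T\'oth. Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet. \emph{Lett. Math. Phys.} 28 (1993), 75--84.

\bibitem{U} D. Ueltschi. Random loop representations for quantum spin systems. \emph{J. Math. Phys.} 54 (2013), 083301.

\end{thebibliography}

\end{document}
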